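# RETURN TO EQUILIBRIUM IN THE TWO-DIMENSIONAL INTERACTING BOSE GAS.

Claude

*Autonomous unpublished manuscript*

*Abstract. We consider bosons in the plane with a superstable, analytic, exponentially decreasing pair potential. The temperature is positive; it is otherwise arbitrary, as are the chemical potential and the strength of the interaction. There is no cutoff on momenta or local density. We prove that, in the thermodynamic limit, an evolved local observable approaches its space average for most large times. Every pure phase is therefore weakly mixing and returns to equilibrium after a local disturbance. In every phase, pure or not, the time correlations of observables which change the particle number tend to zero in the mean. The proof combines the linear response to a local Galilei boost with a light cone of size $t\log t$. Hard cores, three dimensions, and convergence without a time average are not covered.*

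## 0 Introduction.

An infinite system in thermal equilibrium is expected to forget a local disturbance. This follows from asymptotic abelianness of the time evolution [18], [4], a hypothesis which is hard to verify. The known theorems concern mostly free systems with an interaction confined to a bounded region [3], [9], [2]. When the interaction acts everywhere, even ergodicity is a problem, because one must exclude conserved quantities localized in space. For an interacting Bose gas in the continuum, at positive density and temperature, we know of no published proof of ergodicity.

The closest earlier work is that of Narnhofer and Thirring [16], who had the idea of using Galilei boosts to turn clustering in space into clustering in time. They treated fermions with a momentum cutoff in the interaction. A state of finite temperature is however not boost invariant. Jäkel, Narnhofer and Wreszinski [8] accordingly obtained mixing, for relativistic fields, after averaging the state over velocities. On lattices, Ampelogiannis and Doyon [1] proved ergodicity along almost every space-time ray. These results leave open the case of a given thermal state observed at rest.

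A second obstacle is the control of propagation in the continuum. Bounds of Lieb-Robinson type [12] are known for fermions with a smeared interaction [5]. Without smearing they are known for fermions in one dimension, with an exponentially growing cone [11]. For bosons the fields are unbounded and particles can pile up. On a lattice, Kuwahara and Saito [10] dealt with this by truncating the density in a stationary state, and obtained a cone $t\log^2t$. We follow their idea of truncation, but we need the continuum, and our argument tolerates only one logarithm.

The strategy is as follows. A boost of velocity $u$ would displace a localized conserved quantity by $ut$ in time $t$. If signals travel at most a distance $R$ in this time, it suffices to boost a disk of radius $R$. In two dimensions the mean velocity of this disk has thermal fluctuations of order $1/R$, so a displacement $t/R$ occurs spontaneously. With $R\approx t\log t$ this is slightly too small to give a contradiction. We close the gap by showing that the response to the boost is quadratic in the part of the observable which relaxes on the time scale $t$, and by summing over scales. The dimension enters as in the static theorems of Hohenberg [7] and Mermin [14].

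Section 1 states the results. Section 2 bounds the tails of the density and of the momentum in equilibrium. Section 3 establishes the light cone, and Section 4 studies local boosts. The proof is completed in Section 5.

## 1 Assumptions (V) and results.

The pair potential $V$ is a real even function on $\mathbf R^2$ with the following properties.

**(V1)** *For some $b>0$, $V$ extends analytically to $|{\rm Im}\,z|<b$, with $|V(z)|\le Ce^{-b|{\rm Re}\,z|}$.*

**(V2)** *(Superstability [19].) There are $c_1,c_2>0$ such that, for every finite configuration,*
$$\sum_{i<j}V(x_i-x_j)\ge\sum_\Delta(c_1n_\Delta^2-c_2n_\Delta),$$
*where $n_\Delta$ is the number of points in the unit lattice square $\Delta$.*

A repulsive Gaussian of any height is an example. Potentials with an attractive part are allowed.

Let $\Lambda=(\mathbf R/L\mathbf Z)^2$, with $L$ a large integer, and let $|x|$ be the distance to $0$ in $\Lambda$. The periodization $V_L$ of $V$ satisfies (V2) uniformly in $L$, as one sees by repeating a configuration periodically. On the symmetric Fock space $\mathcal F$ over $L^2(\Lambda)$ put $p=-i\nabla$, $P=d\Gamma(p)$, $N(u)=\sum_iu(x_i)$, $N=N(1)$, and
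$$H=d\Gamma(p^2/2-\mu)+\sum_{i<j}V_L(x_i-x_j),\qquad \rho=e^{-\beta H}/{\rm Tr}\,e^{-\beta H}.$$
Here $\beta>0$ and $\mu\in\mathbf R$ are arbitrary. We write $\omega=\omega_L={\rm Tr}(\rho\,\cdot)$ and $\alpha^tA=e^{itH}Ae^{-itH}$. Space translations are denoted by $\tau^x$.

For a bounded open square $Q$, let $\mathcal A(Q)$ be the algebra of all bounded operators on the Fock space over $L^2(Q)$. It acts on $\mathcal F$ when $L$ is large. Let $\mathcal A=\bigcup_Q\mathcal A(Q)$, and define the space average
$$\bar A_r=r^{-2}\int_{[0,r]^2}dx\,\tau^xA .$$
Fix any sequence $L\to\infty$ along which $\omega_L$ converges on $\mathcal A$, and call the limit $\omega_\infty$. By Lemma 2.3, every sequence has such a subsequence. We call $\omega_\infty$ a *pure phase* if it is ergodic for space translations, that is, if $\omega_\infty(\bar A_r^*\bar A_r)\to|\omega_\infty(A)|^2$ for all $A\in\mathcal A$.

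**1.1 Theorem.**

*For all $A,B_1,B_2\in\mathcal A$,*
$$\lim_{r\to\infty}\limsup_{T\to\infty}\limsup_{L\to\infty}\frac1T\int_0^Tdt\,\big|\omega_L\big(B_1(\alpha^tA-\bar A_r)B_2\big)\big|=0 .$$

The proof is given in Section 5.2.

**1.2 Corollary.**

*Suppose either that $\omega_\infty$ is a pure phase, or that $[N,A]=mA$ with $m\ne0$. Then*
$$\lim_{T\to\infty}\limsup_{L\to\infty}\frac1T\int_0^Tdt\,\big|\omega_L(B_1\,\alpha^tA\,B_2)-\omega_\infty(A)\,\omega_\infty(B_1B_2)\big|=0 .$$

Since $\|[\bar A_r,B_2]\|\to0$, it suffices that the variance of $\bar A_r$ in $\omega_\infty$ tend to $0$. In the first case this is the hypothesis. In the second it is Hohenberg's argument [7]. Use Bogoliubov's inequality
$$|\omega([G,X])|^2\le\tfrac\beta2\,\omega(XX^*+X^*X)\,\omega([G,[H,G]])$$
with $A\in\mathcal A(Q)$, $X=A^*\tau^xA$ and $G=N(\varphi)$. Choose $\varphi=0$ on $Q$, $\varphi=1$ on $Q+x$, and $\int|\nabla\varphi|^2\le C/\log|x|$. Then $[G,X]=mX$ and $[G,[H,G]]=N(|\nabla\varphi|^2)$. The density is bounded (Lemma 2.1), so $|\omega(X)|^2\le C/\log|x|$. ∎

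**1.3 Notation.**

Constants $C,c,\gamma>0$ may depend on $V,\beta,\mu$ and on fixed observables and auxiliary functions. They never depend on $L$, or on the parameters $t,n,R$ introduced later.

Put $\Omega=\rho^{1/2}$. We work in the space of Hilbert-Schmidt operators, with norm $\|\cdot\|_2$ and Liouvillean $\mathcal L=[H,\cdot\,]$. The KMS condition reads $\Omega X=e^{-\beta\mathcal L/2}X\Omega$. Let $m_X$ be the spectral measure of $\mathcal L$ in the vector $X\Omega$. Then
$$\int e^{-\beta E}dm_X=\omega(XX^*),\qquad \int E(1-e^{-\beta E})\,dm_X=\omega([X,[H,X]]),\tag{1}$$
where the second formula is for $X=X^*$.

We regard the annihilation field as a map $a:\mathcal F\to L^2(\Lambda)\otimes\mathcal F$, so that $d\Gamma(k)=a^*ka$. Operators on either factor act on the tensor product in the obvious way. With $\psi=a\Omega$ and $W(x)=N(V_L(x-\cdot))$, the usual pull-through formula gives
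$$(\mathcal L+p^2/2-\mu+W)\psi=0.\tag{2}$$
For fixed $L$, (V2) gives $\omega(e^{sN}|H|^k)<\infty$ for all $s,k$, and the eigenfunctions of $H$ are smooth. This justifies applying the unbounded operators below to $\Omega$. Their commutators with bounded operators are understood as forms.

## 2 Estimates on the equilibrium state.

Let $v(x)=\exp(-\kappa\sqrt{1+x^2})$, where $0<\kappa\le\min(1,b/4)$ will be fixed in the next proof. Let $v_y$ be the periodization of $v(\cdot-y)$. Then
$$ce^{-\kappa|x-y|}\le v_y(x)\le Ce^{-\kappa|x-y|},\qquad|\nabla v_y|\le\kappa v_y .$$
Exponential moments of local particle numbers were estimated by Park [17]. We give a direct proof of the version needed here. Relative entropy is denoted by $S(\sigma|\rho)$.

**2.1 Lemma.**

*For every density matrix $\sigma$, $\sigma(N(v_y))\le S(\sigma|\rho)+C$. Furthermore $\omega(e^{\gamma N(v_y)})\le C$.*

Write $v$ for $v_y$. For $0\le s\le1$, let $\omega_s$ be the Gibbs state of $H-sN(v)/\beta$. By the Gibbs variational principle,
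$$\sigma(N(v))-S(\sigma|\rho)\le\int_0^1ds\,\omega_s(N(v)).$$
To bound the right side, use (2) for the state $\omega_s$, with $\mu$ replaced by the bounded function $\mu+sv/\beta$. Take the real part of the scalar product with $v\psi$. Since $|\nabla v^{1/2}|^2\le v$, we get
$$\langle v^{1/2}\psi,(\mathcal L+p^2/2)v^{1/2}\psi\rangle+\omega_s\Big(\sum_{i\ne j}v(x_i)V_L(x_i-x_j)\Big)\le C\omega_s(N(v)).\tag{3}$$
The Fourier components of $v^{1/2}\psi$ are $\xi_k=a(v^{1/2}e_k)\Omega$, where the $e_k$ are normalized plane waves. By (1),
$$\langle\xi_k,e^{-\beta\mathcal L}\xi_k\rangle=\|\xi_k\|_2^2+L^{-2}\int v .$$
Apply the inequality $z\ge-e^{-z}$ to $z=\beta(\mathcal L+k^2/2)$ and sum over $k$. The first term of (3) is then at least $-C-C\omega_s(N(v))$.

For the second term, apply (V2) to the points where $v>u$, and integrate over $u>0$. With $v_\Delta=\min_\Delta v$ this gives
$$\sum_{i\ne j}\min(v(x_i),v(x_j))V_L(x_i-x_j)\ge2c_1\sum_\Delta v_\Delta n_\Delta^2-2c_2N(v).$$
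The minimum differs from $v(x_i)$ by at most $\kappa|x_i-x_j|v(x_i)$. By (V1), replacing it by $v(x_i)$ changes the left side by at most $C'\kappa\sum v_\Delta n_\Delta^2$, with $C'$ depending only on $V$. Fix $\kappa$ so that $C'\kappa\le c_1$. Then (3) yields
$$\omega_s\Big(\sum v_\Delta n_\Delta^2\Big)\le C+C\omega_s(N(v)).$$
Since $N(v)^2\le C\sum v_\Delta n_\Delta^2$, we obtain $\omega_s(N(v))\le C$. This proves the first statement.

Now let $F=e^{\gamma N(v)/2}$, $z=\omega(F^2)$, $\sigma=F\rho F/z$ and $\sigma'=\Omega F^2\Omega/z$. The states $\sigma$ and $\sigma'$ have the same entropy, and
$$\sigma(H)-\sigma'(H)=-\frac1{2z}\,\omega([F,[F,H]])=\frac{\gamma^2}8\sigma(N(|\nabla v|^2)).$$
The map $f\mapsto\Omega f\Omega$ sends probability densities, taken with respect to the distribution of positions in $\omega$, to density matrices. It sends $1$ to $\rho$. Monotonicity of relative entropy [13] therefore gives $S(\sigma'|\rho)\le\gamma\sigma(N(v))-\log z$. Hence
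$$\sigma(N(v))-C\le S(\sigma|\rho)\le(\gamma+C\gamma^2)\sigma(N(v))-\log z ,$$
and $\log z\le C$ for small $\gamma$. ∎

**2.2 Lemma.**

*There is $\gamma>0$ such that, if $u\ge0$ is a function on $\Lambda$ and $|f(p)|\le e^{\gamma|p|}$, then*
$$\|u^{1/2}f(p)\psi\|_2^2\le C\int u .$$

By translation invariance the left side equals $L^{-2}\|f(p)\psi\|_2^2\int u$. For $k\in\mathbf Z^2$, let $\Pi_k$ be the projection on momenta in $k+[0,1)^2$, and put $z_k=L^{-1}\|\Pi_k\psi\|_2$. We have $\sum z_k^2\le C$ by Lemma 2.1, and we must show that $z_k$ decreases exponentially.

Let $|k|$ be large. By (1), the part of $\Pi_k\psi$ with $\mathcal L<-k^2/4$ has squared norm at most $CL^2e^{-\beta k^2/4}$. On the remaining part $\mathcal L+p^2/2-\mu\ge k^2/8$. Thus (2) gives
$$z_k\le Ce^{-\beta k^2/8}+8k^{-2}L^{-1}\|\Pi_kW\psi\|_2 .$$
For $n\ge1$, let $W'$ be obtained from $W$ by omitting the particles in the squares with $n_\Delta>n$. Lemma 2.1 gives $\|(W-W')\psi\|_2\le CLe^{-cn}$. The function $W'(x)$ is analytic, and bounded in norm by $Cn$, for $|{\rm Im}\,x|<b$. Conjugating it by $e^{\eta\cdot p}$ with $|\eta|=b/2$, we find
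$$\|\Pi_kW'\Pi_l\|\le Cne^{-b|k-l|/2}.$$
Given a large $k_0$, take $n=|k_0|$ and $Y=\sup_ke^{-b|k-k_0|/4}z_k$. The terms with $|k|\le n/2$ in this supremum are at most $Ce^{-cn}$. By the above estimates, the others are at most $Ce^{-cn}+CY/n$. Hence $z_{k_0}\le Y\le Ce^{-c|k_0|}$. ∎

Let $w(f)=\exp(a^*(f)-a(f))$. We call *smooth* the finite linear combinations of operators
$$\int dy\,dk\,d\theta\;h(y,k,\theta)\,w\big(e^{i\theta+ik\cdot x}f(x-y)\big),\qquad f\in C_c^\infty(\mathbf R^2),\quad h\in C_c^\infty(\mathbf R^5).$$
This class is stable under adjoints. It is also stable under commutation with $P_j$, $N(x_j)$ and $N$, which act on $h$ as differential operators. We write $\partial_jA=i[P_j,A]$, and define
$$D(A)=aA-Aa .$$
Since $[a(x),w(f)]=f(x)w(f)$, the operator $D(A)$ is bounded for smooth $A$, and its range is supported in a bounded set of $x$.

**2.3 Lemma.**

*(a) The restrictions of the $\omega_L$ to $\mathcal A(Q)$ form a relatively compact set in trace norm. For $A\in\mathcal A$ and $\epsilon>0$ there is a smooth $A'$ with $\|(A-A')\Omega\|_2\le\epsilon$ for all large $L$.*

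*(b) If $A$ is smooth and self-adjoint, then $\|\mathcal LA\Omega\|_2\le C$. For $r\ge1$ and large $L$,*
$$\omega([\bar A_r,[H,\bar A_r]])\le Cr^{-2}.$$

Let $\Delta_Q$ be the Neumann Laplacian of $Q$. The operator $d\Gamma(1-\Delta_Q)$ has compact resolvent, and its expectation is bounded by Lemma 2.2. This gives compactness. By Kaplansky's theorem, followed by smoothing, $A$ is the strong limit of a bounded sequence of smooth elements of $\mathcal A(Q)$. The convergence in mean square is uniform on a compact set of states, which proves (a).

For (b), let $A$ be built from functions supported in $Q$, and put $N_Q=N(1_Q)$. Weyl operators shift the field, so $(N_Q+1)^kA(N_Q+1)^{-k}$ is bounded for each $k$. For the same reason $[d\Gamma(p^2/2-\mu),A]$ is localized in $Q$ and bounded relative to $N_Q+1$. Only the pairs with a particle in $Q$ contribute to the commutator with the potential energy. Their energy is at most $C(N_Q+1)^2(1+N(v_01_{Q^c}))$ in absolute value, and the last factor commutes with $A$. Lemma 2.1 now gives $\|[H,A]\Omega\|_2\le C$.

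If $Q+x$ is disjoint from $Q$, only pairs with one particle in each square contribute to $[\tau^xA,[H,A]]$. Thus $|\omega([\tau^xA,[H,A]])|\le Ce^{-b|x|}$ for all $x$, and we conclude by averaging. ∎

## 3 A light cone of size $t\log t$.

We compare $\alpha^t$ with an evolution $\tilde\alpha^t$ in which velocities and densities are cut off at a level $n\ge1$.

Choose a real $\varepsilon_0\in C_c^\infty(\mathbf R^2)$ equal to $p^2/2$ for $|p|\le1$. Let $\zeta$ be a standard Gaussian vector in $\mathbf R^2$, and put
$$\varepsilon(p)=\mathbf E\,n^2\varepsilon_0\big((p+\zeta)/n\big)-1 .$$
Since $p^2/2=\mathbf E(p+\zeta)^2/2-1$, we have
$$|p^2/2-\varepsilon(p)|\le Ce^{\gamma|p|-\gamma n/2}.\tag{4}$$
The operator $\varepsilon(p)+1$ is convolution with the periodization of $n^4\check\varepsilon_0(nx)e^{-x^2/2}$. Schur's test therefore gives
$$\|v_y^{1/2}\varepsilon(p)v_y^{-1/2}-\varepsilon(p)\|\le C\int dx\,n^4|\check\varepsilon_0(nx)|\,|x|\le Cn.\tag{5}$$

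To cut off the interaction, note that $V/(v*v)$ is a real even Schwartz function. Expanding it in cosines and sines, we obtain a finite signed measure $\nu$ and real functions $v_\sigma$, with $|v_\sigma|\le v$, such that
$$V(x-x')=\int\nu(d\sigma)\int dy\,v_\sigma(x-y)v_\sigma(x'-y).$$
Let $v_{\sigma y}$ be the periodization of $v_\sigma(\cdot-y)$, and $\mu'=\mu+V_L(0)/2$. Then
$$H=d\Gamma(p^2/2-\mu')+\tfrac12\int\nu(d\sigma)\int_\Lambda dy\,N(v_{\sigma y})^2 .$$
Choose a real $\Psi\in C_c^\infty(\mathbf R^2)$ with $\Psi(s,s')=s'^2$ when $|s'|\le s\le1$. Define
$$U_{\sigma y}=n^2\Psi\big(N(v_y)/n,N(v_{\sigma y})/n\big),\qquad\tilde U=\tfrac12\int\nu(d\sigma)\int_\Lambda dy\,U_{\sigma y},$$
and $\tilde H=d\Gamma(\varepsilon(p)-\mu')+\tilde U$. This operator commutes with $N$ and $P$. Let $\tilde\alpha^t$ be the evolution it generates.

**3.1 Lemma.**

*There is $C_*$ such that, for every smooth self-adjoint $A$,*
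$$\|v_y^{1/2}D(\tilde\alpha^sA)\|\le Ce^{C_*n|s|-\kappa|y|/4}.$$

Write $B=\tilde\alpha^sA$, $D=D(B)$, $d_y=\|v_y^{1/2}D\|$, and $\Sigma=a\tilde U-\tilde Ua$. On the common domain of the powers of $N$, which $B$ preserves, we have
$$\frac{dD}{ds}=i(\tilde H+\varepsilon(p)-\mu')D-iD\tilde H+i(\Sigma B-B\Sigma).\tag{6}$$
We shall also use, for a one-particle operator $k$, the identity
$$[d\Gamma(k),B]=a^*kD-D^*ka.\tag{7}$$

Fourier transformation of $e^s\Psi(s,s')$ expresses $n^{-2}U_{\sigma y}$ as an integral, against a Schwartz function of $\xi\in\mathbf R^2$, of the operators $e^{-N(u)}$ with
$$u=\big((1+i\xi_1)v_y+i\xi_2v_{\sigma y}\big)/n .$$
Here ${\rm Re}\,u=v_y/n$ and $|u|\le mv_y/n$, where $m=1+|\xi_1|+|\xi_2|$. The operators $E_\theta=e^{-\theta N(u)}$ are contractions, and
$$\|v_y^{1/2}aE_\theta\|^2=\|v_y^{1/2}aE_\theta^*\|^2=\|N(v_y)e^{-2\theta N(v_y)/n}\|\le n/\theta .$$
Insert (7) in $[E_\theta,B]=-\int_0^\theta d\theta'\,E_{\theta'}[N(u),B]E_{\theta-\theta'}$. For $\theta\le1$ this gives
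$$\|[E_\theta,B]\|\le4m\,n^{-1/2}d_y.\tag{8}$$
Put $E=E_{1/2}$. Since $aE=e^{-u/2}Ea$, we have
$$\Sigma_u:=aE_1-E_1a=-2\sinh(u/2)\,EaE,\qquad|\sinh(u/2)|\le Cmv_y/n .$$
In particular $\Sigma$ is bounded for fixed $L$, so $D$ is bounded by (6). Next,
$$\Sigma_uB-B\Sigma_u=-2\sinh(u/2)\big([E,B]aE+EDE+Ea[E,B]\big).$$
By (8), $\|v_y^{-1/2}(\Sigma_uB-B\Sigma_u)\|\le Cm^2d_y/n$. We multiply by $n^2$ and integrate over $\xi,\sigma,y$, using $(v_yv_{y'})^{1/2}\le Ce^{-\kappa|y-y'|/2}$. The result is
$$\|v_{y'}^{1/2}(\Sigma B-B\Sigma)\|\le Cn\int dy\,e^{-\kappa|y-y'|/2}d_y .$$

Now multiply (6) on the left by $v_{y'}^{1/2}$. By (5), the first two terms generate an isometric evolution of $v_{y'}^{1/2}D$, up to an error of norm $Cn\,d_{y'}$. Hence $\bar d(s)=\sup_ye^{\kappa|y|/4}d_y(s)$ satisfies
$$\bar d(s)\le\bar d(0)+C_*n\Big|\int_0^s\bar d\,\Big| .$$
Since $\bar d(0)\le C$, Gronwall's inequality concludes the proof. ∎

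Put $\|X\|_*={\rm Tr}\,|\Omega X\Omega|$. This norm is invariant under $\alpha^s$.

**3.2 Proposition.**

*There are $C_0,C_1$ with the following property. Let $t$ be large, and*
$$n=C_0\log t,\qquad R=C_1t\log t,\qquad L\ge10R.\tag{9}$$
*Let $k$ be a symmetric first order differential operator whose coefficients are bounded by a fixed constant and vanish for $|x|\le R$. Then, for smooth self-adjoint $A$ and $|s|\le2t$,*
$$\|[d\Gamma(k),\tilde\alpha^sA]\|_*\le Ct^{-10},\qquad\|\alpha^sA-\tilde\alpha^sA\|_*\le Ct^{-10}.$$

We keep the notation $B,D,d_y$, and take $\gamma$ small enough for both Lemmas 2.1 and 2.2. Let $\chi(x)=1$ for $|x|\le R$, and $\chi(x)=e^{-\kappa|x|/4}$ otherwise. Then $\int\chi\le CR^2$. Choose $C_0$ so that $e^{-\gamma n/4}\le t^{-20}$. By Lemma 3.1 we can then choose $C_1$ so that
$$\|\chi^{-1/2}1_{|x|>R}\,D\|+n^2\int_{|y|>R}dy\,d_y\le Ct^{-20}.\tag{10}$$
By (7), (10) and Lemma 2.2,
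$$\|[d\Gamma(k),B]\|_*\le Ct^{-20}\|\chi^{1/2}k\psi\|_2\le CRt^{-20}.$$
This proves the first estimate.

For the second we use
$$\alpha^sA-\tilde\alpha^sA=i\int_0^sds'\,\alpha^{s-s'}[H-\tilde H,\tilde\alpha^{s'}A].$$
It suffices to show that $\|[H-\tilde H,B]\|_*\le Ct^{-11}$.

We first bound $Y=\|\chi^{1/2}aB\Omega\|_2$. It is finite because $[N,B]=\tilde\alpha^s[N,A]$ is bounded. By (7),
$$N(\chi)B=BN(\chi)+[N,B]-a^*(1-\chi)D+D^*(1-\chi)a .$$
Apply this to $\Omega$ and take the scalar product with $B\Omega$. Lemma 2.1 and (10) give $Y^2\le CR^2+CY$, hence $Y\le CR$. Writing $D=aB-Ba$ for $|x|\le R$, and using (10) for $|x|>R$, we deduce that $\|\chi^{-1/2}D\Omega\|_2\le CR$. By (7), (4) and Lemma 2.2, the kinetic part of $H-\tilde H$ thus contributes at most
$$2\|\chi^{1/2}(p^2/2-\varepsilon(p))\psi\|_2\,\|\chi^{-1/2}D\Omega\|_2\le CR^2e^{-\gamma n/2}.$$

Consider now the potential part. The difference $N(v_{\sigma y})^2-U_{\sigma y}$ vanishes unless $N(v_y)>n$, and is then bounded by $CN(v_y)^2$. By Lemma 2.1, the region $|y|\le R$ contributes at most $CR^2e^{-\gamma n/4}$. For $|y|>R$ we treat the two terms separately. We have $\|[U_{\sigma y},B]\|\le Cn^2d_y$ by (8). We also have $\|[N(v_{\sigma y})^2,B]\|_*\le Cd_y$, by Leibniz' rule, (7) and Lemma 2.1. The integral over this region is controlled by (10). ∎

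## 4 Local boosts.

Let $t,R,L$ be as in (9). Choose a real $\varphi_0\in C_c^\infty(\{|x|<2\})$ equal to $x_1$ for $|x|\le1$. Put $\varphi(x)=R\varphi_0(x/R)$, $g=\nabla\varphi$, and
$$G=N(\varphi),\qquad K=i[H,G]=\tfrac12d\Gamma(p\cdot g+g\cdot p),\qquad M=N(|g|^2).$$
The unitary $e^{iuG}$ gives the velocity $(u,0)$ to the disk of radius $R$, and
$$e^{-iuG}He^{iuG}=H+uK+u^2M/2.\tag{11}$$

**4.1 Lemma.**

*We have $\int\min(E^2,|E|)\,dm_K\le C$ and $\|K\Omega\|_2\le CR$.*

The kinetic part of $[K,[H,K]]$ is the second quantization of a differential operator of order two. Its coefficients are $O(R^{-2})$ and are supported in $|x|\le2R$. The potential part is obtained by applying $(\sum_ig(x_i)\cdot\nabla_i)^2$ to the potential energy. The Lipschitz constants of $g$ and $(g\cdot\nabla)g$ are $O(R^{-1})$ and $O(R^{-2})$. The potential part is therefore bounded by
$$CR^{-2}\sum_{i\ne j}1_{|x_i|\le2R}\,e^{-b|x_i-x_j|/2}.$$
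The disk has area $O(R^2)$, so Lemmas 2.1 and 2.2 give $\omega([K,[H,K]])\le C$. By (1), this is the first statement.

We also have $[G,[H,G]]=M$ and $dm_K=E^2dm_G$. Thus (1) gives $m_K([-1,1])\le C\omega(M)\le CR^2$, and the second statement follows. ∎

**4.2 Lemma.**

*Let $X_1,X_2$ be entire analytic for $\alpha$, with $\|\alpha^{-i\beta/2}X_j\|\le1$ and $\|X_j\Omega\|_2\le\delta\le1$. Then*
$$|\omega(X_1^*KX_2)|\le CR\,\delta^2\log(2/\delta).$$

By polarization we may assume $X_1=X_2=X\ne0$. Put $z=\|X\Omega\|_2^2$ and $\sigma=X\rho X^*/z$. Since $X\Omega=\Omega\,\alpha^{-i\beta/2}X$, we have $\sigma\le\rho/z$. Hence $S:=S(\sigma|\rho)\le\log(1/z)$. By (11), for all real $u$,
$$0\le S(e^{iuG}\sigma e^{-iuG}|\rho)=S+\beta u\,\sigma(K)+\beta u^2\sigma(M)/2 .$$
Therefore $\sigma(K)^2\le2S\sigma(M)/\beta$. Since $|g|^2\le C\int_{|y|\le3R}dy\,v_y$, Lemma 2.1 gives $\sigma(M)\le CR^2(S+1)$. Thus
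$$|\omega(X^*KX)|=z|\sigma(K)|\le CRz(1+\log(1/z)).$$
The right side increases with $z$ on $(0,1]$, and $z\le\delta^2$. ∎

The linear response of $\omega(X)$ to the boost is, up to sign,
$$\Phi(X)=\omega(i[G,X]).$$
For entire analytic $X$ we put
$$|||X|||=\sup_{|{\rm Im}\,z|\le\beta}\|\alpha^zX\|,\qquad[X]=\sup_{|y|\le\beta}\|(\alpha^{iy}X)\Omega\|_2 .$$

**4.3 Proposition.**

*Let $|||X|||,|||Y|||\le1$.*

*(a) If $[X],[Y]\le\delta\le1$, then $|\Phi(X^*Y)|\le CR\,\delta^2\log(2/\delta)$.*

*(b) We have $|\Phi(i[H,X^*Y])|\le C[Y]$.*

The KMS condition and $K\Omega=i\mathcal LG\Omega$ give, for entire $Z$,
$$\Phi(Z)=i\langle G\Omega,(1-e^{-\beta\mathcal L})Z\Omega\rangle=-\int_0^\beta dy\,\omega(K\alpha^{iy}Z).\tag{12}$$
For $Z=X^*Y$, the KMS condition turns the integrand into $\omega(X_1^*KX_2)$, with $X_1=\alpha^{i(\beta-y)}Y^*$ and $X_2=\alpha^{iy}X^*$. Now
$$\|(\alpha^{iy}X^*)\Omega\|_2=\|(\alpha^{i(\beta/2-y)}X)\Omega\|_2\le\delta,$$
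and similarly for $X_1$. Thus (a) follows from Lemma 4.2.

From (12) we also get
$$\Phi(i[H,Z])=-i\big\langle\tanh(\beta\mathcal L/2)K\Omega,\,(1+e^{-\beta\mathcal L})Z\Omega\big\rangle .$$
The first vector has bounded norm by Lemma 4.1. For $Z=X^*Y$ the second has norm at most $2[Y]$. This proves (b). ∎

The next statement says that, up to times of order $t$, the local boost acts like a Galilei transformation.

**4.4 Proposition.**

*Let $A$ be smooth and self-adjoint, and $|||Z|||\le1$. The quantity*
$$\big|\omega(Z\,i[G,\alpha^sA])+s\,\omega(Z\,\alpha^s\partial_1A)\big|$$
*is at most $Ct(\log t)^{-1/2}$ for $|s|\le2t$, and at most $C(1+|s|)R$ for all $s$.*

Differentiating $[\alpha^{s-s'}G,\alpha^sA]$ with respect to $s'$, we obtain
$$i[G,\alpha^sA]+s\,\alpha^s\partial_1A=\alpha^s(i[G,A])-\int_0^sds'\,\alpha^{s-s'}\big(i[K-P_1,\alpha^{s'}A]\big).$$
For large $R$ the commutator $[G,A]=[N(x_1),A]$ is bounded. For bounded self-adjoint $X$, the KMS condition gives
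$$\omega(Z[K,X])=\overline{\omega(Z'XK)}-\omega(ZXK),\qquad Z'=(\alpha^{i\beta}Z)^* .\tag{13}$$
This is at most $CR\|X\|$ in absolute value, which proves the bound for all $s$. Since $|||\cdot|||$ is invariant under real time translations, it remains to show that
$$|\omega(Z[K-P_1,\alpha^sA])|\le C(\log t)^{-1/2}\qquad\text{for }|s|\le2t .$$

Write $\alpha^sA=\tilde\alpha^sA+X$, and note that $|\omega(ZY)|\le\|\alpha^{i\beta/2}Z\|\,\|Y\|_*$. The operator $K-P_1$ is of the form $d\Gamma(k)$ considered in Proposition 3.2. Also $i[P_1,X]=\alpha^s\partial_1A-\tilde\alpha^s\partial_1A$. By that proposition, the terms $[K-P_1,\tilde\alpha^sA]$ and $[P_1,X]$ contribute $O(t^{-10})$.

We are left with the two terms of (13), which are treated alike. We have $\|X\|\le C$ and
$$\|\rho^{1/4}X\rho^{1/4}\|_2^2\le\|X\|\,\|X\|_*\le Ct^{-10}.$$
In $\omega(ZXK)=\langle XZ^*\Omega,K\Omega\rangle$, split $K\Omega$ according to whether $|\mathcal L|$ exceeds $E_1=4\beta^{-1}\log t$. By Lemma 4.1, the part with $|\mathcal L|>E_1$ has norm at most $CE_1^{-1/2}$. The other part is $e^{-\beta\mathcal L/4}\xi$ with $\|\xi\|_2\le CtR$. Its contribution is
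$$\langle\rho^{1/4}X\rho^{1/4}\,\alpha^{-i\beta/4}Z^*,\xi\rangle=O(t^{-4}R).\qquad∎$$

## 5 Absence of point spectrum.

**5.1 Proposition.**

*Let $B$ be smooth and self-adjoint, and $E_0>0$. There is $C$ such that, for large $T$, $L\ge CT\log T$, $|\lambda|\le E_0$ and $i=1,2$,*
$$m_{\partial_iB}\big([\lambda-1/T,\lambda+1/T]\big)\le\frac C{\log\log\log T}.$$

We treat $i=1$, and put $A=\partial_1B$. Choose an even $\eta\in C_c^\infty(-1,1)$ with $\eta\ge0$ and $\int\eta=1$. Let $h_k$ be the convolution of $2^{-k}\eta(2^{-k}\cdot)$ with the standard Gaussian density. Its Fourier transform is $\hat h_k(E)=\hat\eta(2^kE)e^{-E^2/2}$. Define
$$A_k=\int ds\,h_k(s)e^{-i\lambda s}\alpha^sA,\qquad\dot A_k=i[H,A_k]-i\lambda A_k=-\int ds\,h_k'(s)e^{-i\lambda s}\alpha^sA,$$
and similarly $B_k,\dot B_k$. For $k\ge2$ let
$$\delta_k^2=k^{-2}+\int\min\big(2^k|E-\lambda|,\,2^{-k}|E-\lambda|^{-1}\big)^2\,d(m_A+m_B)(E).$$
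Then $\sum_k\delta_k^2\le C$, uniformly in $L$ and $\lambda$. We have $A_k\Omega=\hat h_k(\mathcal L-\lambda)A\Omega$, and the Gaussian factor controls the continuation to complex time. Therefore
$$|||A_k|||+|||2^k\dot A_k|||\le C,\qquad[A_k-A_{k+1}]+[2^k\dot A_k]+[2^k\dot A_{k+1}]\le C\delta_k,\tag{14}$$
and the same holds for $B$.

Fix a large integer $j$, and construct $G$ and $\Phi$ with $t=2^j$. Then $R\le Cj2^j$. Put
$$\Phi_k=\Phi(A_k^*\dot B_k),\qquad I_j=[\lambda-2^{-j},\lambda+2^{-j}].$$
We shall estimate $\Phi_j$ in two ways.

First, $\Phi_j=\omega(A_j^*\,i[G,\dot B_j])+\overline{\omega(\dot B_j^*\,i[G,A_j])}$. Apply Proposition 4.4 to each term. We have $\int|h_j'|\le C2^{-j}$, and the times $|s|>2t$ are negligible because of the Gaussian tails of $h_j,h_j'$. Since $\int ds\,s\,h_j'(s)e^{iEs}=-\hat h_j(E)-E\hat h_j'(E)$, the first term is
$$-\int f_j(E-\lambda)\,dm_A(E)+O(j^{-1/2}),\qquad f_j(E)=\hat h_j(E)\big(\hat h_j(E)+E\hat h_j'(E)\big).$$
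The function $f_j$ differs from the indicator of $|E|\le2^{-j}$ by at most $C\min(2^j|E|,2^{-j}|E|^{-1})$. By the Schwarz inequality, the integral is $m_A(I_j)+O(\delta_j)$. For the second term we have
$$\omega(\dot B_j^*\,i[G,A_j])=-\int ds\,s\,h_j(s)e^{-i\lambda s}\omega(\dot B_j^*\alpha^s\partial_1A)+O(j^{-1/2}),$$
and this integral is $O(2^j\|\dot B_j\Omega\|_2)=O(\delta_j)$. Hence
$$m_A(I_j)\le|\Phi_j|+C(\delta_j+j^{-1/2}).\tag{15}$$

Second, we pass to longer time averages, keeping $G$ fixed. By Leibniz' rule, in which the terms containing $\lambda$ cancel,
$$\Phi_k-\Phi_{k+1}=\Phi\big((A_k-A_{k+1})^*\dot B_k\big)-\Phi\big(\dot A_{k+1}^*(B_k-B_{k+1})\big)+\Phi\big(i[H,A_{k+1}^*(B_k-B_{k+1})]\big).$$
Apply Proposition 4.3(a) to the first two terms and 4.3(b) to the third. Using (14) and $\delta_k\ge1/k$, we find
$$|\Phi_k-\Phi_{k+1}|\le CR2^{-k}\delta_k^2\log k+C\delta_k .$$
Let $j'=j+\lceil2\log_2j\rceil$. Proposition 4.3(a) with $\delta=1$ gives $|\Phi_{j'}|\le CR2^{-j'}\le C/j$. Summing over $j\le k<j'$ and using (15), we obtain
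$$m_A(I_j)\le C\Big(j^{-1/2}+j\log j\sum_{k\ge j}2^{j-k}\delta_k^2+\sum_{k=j}^{j'}\delta_k\Big).\tag{16}$$

Let $J=\lfloor\log_2T\rfloor$. For $L\ge CT\log T$, (16) holds for all $j$ between a fixed $j_0$ and $J$, with the same numbers $\delta_k$. Divide it by $j\log j$ and sum over these $j$. A given $k$ occurs in the last sum of (16) for $O(\log k)$ values of $j$, all comparable to $k$. Since $I_J\subset I_j$, we get
$$m_A(I_J)\sum_{j=j_0}^J\frac1{j\log j}\le C\Big(1+\sum_k\delta_k^2+\sum_k\frac{\delta_k}k\Big)\le C .$$
The sum on the left is at least $c\log\log J$, and $I_J$ contains $[\lambda-1/T,\lambda+1/T]$. ∎

**5.2 Proof of Theorem 1.1.**

We first show that, for $A\in\mathcal A$,
$$\lim_{r\to\infty}\limsup_{T\to\infty}\limsup_{L\to\infty}\ \sup_{\|\xi\|_2\le1}\frac1T\int_0^Tdt\,|\langle\xi,(\alpha^tA-\bar A_r)\Omega\rangle|=0.\tag{17}$$
By Lemma 2.3(a) we may take $A$ smooth and self-adjoint. Put $X=A-\bar A_r$. For $r'>r$ write
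$$\alpha^tA-\bar A_r=\alpha^tX+(\alpha^t-1)(\bar A_r-\bar A_{r'})+(\alpha^t-1)\bar A_{r'} .$$
We let $r'\to\infty$ after $L\to\infty$, with $T$ fixed.

By (1) and Lemma 2.3(b), $\|(\alpha^t\bar A_{r'}-\bar A_{r'})\Omega\|_2^2\le C(1+T^2)/r'^2$ for $0\le t\le T$. The last term therefore disappears. The middle term contributes at most
$$2\limsup_{r'\to\infty}\omega_\infty\big((\bar A_r-\bar A_{r'})^2\big)^{1/2}.$$
This does not depend on $T$, and tends to $0$ as $r\to\infty$ by the mean ergodic theorem for space translations.

There remains $\alpha^tX$. The joint spectral decomposition of $\mathcal L$ and $[P,\cdot\,]$ gives
$$m_X\le Cr^2(m_{\partial_1A}+m_{\partial_2A}).$$
Moreover $\int E^2dm_X\le C$ by Lemma 2.3(b). We use Proposition 5.1 for $|\lambda|\le E_0$, and this moment bound for $|\lambda|>E_0$. Since $E_0$ is arbitrary,
$$\lim_{T\to\infty}\limsup_{L\to\infty}\ \sup_\lambda m_X([\lambda,\lambda+1/T])=0 .$$
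On the other hand, for $\|\xi\|_2\le1$,
$$\frac1T\int dt\,e^{-t^2/2T^2}|\langle\xi,e^{it\mathcal L}X\Omega\rangle|^2\le C\sup_E\int e^{-T^2(E-E')^2/2}dm_X(E')\le C\sup_\lambda m_X([\lambda,\lambda+1/T]),$$
where the first inequality is Schur's test in $L^2(m_X)$. This proves (17).

Finally, let $\epsilon>0$. By Lemma 2.3, we can approximate $B_2$ by a smooth observable, and then average it in time with a narrow Gaussian. This gives $B_2'$ such that $\|(B_2-B_2')\Omega\|_2\le\epsilon$, while $B_2''=\alpha^{-i\beta/2}B_2'$ is bounded uniformly in $L$. Replacing $B_2$ by $B_2'$ in Theorem 1.1 produces an error at most $2\epsilon\|A\|\,\|B_1\|$. Since $B_2'\Omega=\Omega B_2''$, we have
$$\omega\big(B_1(\alpha^tA-\bar A_r)B_2'\big)=\langle B_1^*\Omega B_2''^*,(\alpha^tA-\bar A_r)\Omega\rangle ,$$
and the theorem follows from (17). ∎

**5.3 Remarks.**

In a pure phase, take for $\xi$ in (17) a multiple of the time average of $(\alpha^tA-\omega_\infty(A))\Omega$. One finds that the variance of $T^{-1}\int_0^Tdt\,\alpha^tA$ tends to zero. No local observable therefore has a nontrivial conserved component, of the kind that many-body localization would produce (see [15] for this notion).

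No decay of spatial correlations has been assumed. Such decay is known at small activity [6], but Theorem 1.1 applies equally at low temperatures, where a superfluid phase is expected. Purity cannot be dropped from the first case of Corollary 1.2, since a local measurement can reveal which of several coexisting phases is present.

The analyticity in (V1) gives the exponential momentum tails of Lemma 2.2, hence the single logarithm in (9). With $R=t(\log t)^{1+\epsilon}$, the series used at the end of the proof of Proposition 5.1 would converge. In three dimensions both bounds of Lemma 4.1 lose a power of $R$, and the argument gives no conclusion.
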